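\documentclass[leqno,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}

\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introproblem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rL}{\mathrm{L}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
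\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Cstar}{\mathrm{C}^*}

\title{Rigid stabilisers, Neretin groups and non-amenable group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the group von Neumann algebra of every Neretin group is non-amenable, and that it is a full factor. In particular, the group $\Cstar$-algebras of Neretin groups are not nuclear. Non-amenability and factoriality follow from a general theorem on locally compact groups acting on the Cantor set with non-compact rigid stabilisers. This theorem also covers non-proper actions on trees, and it allows us to decide for each of Le Boudec's groups $\rG(F,F')$ whether its von Neumann algebra is amenable. The proof uses the tracial corners cut out by averaging projections.
\end{abstract}

\section{Introduction}

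The Neretin group $\cN_{d,k}$, for $d,k\geq 2$, consists of the almost automorphisms of the rooted tree whose root has $k$ children and whose other vertices have $d$ children. Neretin groups are basic examples of non-linear simple locally compact groups \cite{Kap,CDM}, and they gave the first simple locally compact groups without lattices \cite{BCGM}. Their representation theory has been taken up only recently. Caprace, Le Boudec and Matte Bon proved that they are not of type I \cite{CLM}. Arimoto showed that the von Neumann algebra of a natural open amenable subgroup is of type II \cite{Ari}. Morando then proved that the group von Neumann algebra $\rL(\cN_{d,k})$ is a factor of type ${\rm II}_\infty$ \cite{Mor}, which gave the first non-discrete simple groups with factorial regular representation. There is only one amenable ${\rm II}_\infty$ factor with separable predual \cite{Con76}, so the first step towards identifying these factors is the following problem. To our knowledge it has remained open.

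\begin{introproblem}\label{prob:main}
Is $\rL(\cN_{d,k})$ amenable? If not, does it have non-trivial centralising sequences?
\end{introproblem}

Non-amenability of the group does not answer this. The automorphism group of a regular tree of finite degree at least three contains non-abelian free lattices, and yet it is of type I. The classical criteria for non-amenability of $\rL(G)$ require that $G$ be non-amenable and inner amenable \cite{LP}, or that a compact open subgroup have a non-amenable normaliser \cite[Proposition 8.1]{Rau}. Houdayer and Raum \cite{HR} went beyond them for groups acting properly on trees, using open subgroups that split over a compact open subgroup. The type I property of non-amenable closed groups acting minimally on locally finite trees has since been completely determined \cite{CKM,HM}. Neretin groups lie outside this framework. We solve both parts of Problem \ref{prob:main}.

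\begin{introtheorem}\label{thm:neretin}
For all $d,k\geq 2$, the factor $\rL(\cN_{d,k})$ is non-amenable and full.
\end{introtheorem}

Non-amenability is a case of our main result, whose assumptions are purely dynamical. Let $G$ act on the Cantor set $\Omega$. The \emph{rigid stabiliser} of a clopen set $W$ is the subgroup $\rR(W)$ that fixes $\Omega\setminus W$ pointwise. An element $h$ \emph{contracts} a non-empty clopen set $B$ if the sets $h^jB$ converge to a point as $j\to\infty$. We then call $h$ \emph{locally contracting}.

\begin{introtheorem}\label{thm:main}
Let $G$ be a locally compact group acting faithfully and minimally on the Cantor set. Assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item the rigid stabiliser of every non-empty clopen set is non-compact, and
\item every non-trivial normal subgroup of $G$ contains a locally contracting element.
\end{enumerate}
Then $\rL(G)$ is a non-amenable factor. In particular, $G$ is not of type ${\rm I}$, and neither $\Cstar_{\rm red}(G)$ nor $\Cstar_{\max}(G)$ is nuclear.
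\end{introtheorem}

Normal subgroups in (b) need not be closed. Condition (b) holds for an abstractly simple group with one locally contracting element. Both conditions hold as soon as $G$ contains a Higman--Thompson group in its standard action (Corollary \ref{cor:thompson}), so the theorem applies to the variants of Neretin groups in \cite{CDM}. We assume neither unimodularity nor compact generation. Factoriality of $\rL(\cN_{d,k})$ is Morando's theorem, of which we obtain an independent proof. The examples in the following table all satisfy (b). They show that ``non-compact'' cannot be weakened to ``non-trivial'' in (a). Here $\rU(F)$ is the Burger--Mozes group of $F\leq \mathrm S_n$, with $n\geq3$.

\begin{center}
\begin{tabular}{lll}
\toprule
Group & $\rR(W)$ for $\emptyset\neq W\neq\Omega$ & $\rL(G)$ \\
\midrule
$\rU(F)$, $F$ 2-transitive & compact and infinite & type I \\
$\rU(F)$, $F$ not 2-transitive & compact & non-amenable \cite{HR} \\
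$\cN_{d,k}$ & non-compact & non-amenable factor \\
\bottomrule
\end{tabular}
\end{center}

Theorem \ref{thm:main} also applies to actions on trees that are not proper. The main examples are Le Boudec's groups $\rG(F,F')$ \cite{LB}, whose elements act locally by $F'$ at all vertices and by $F$ at all but finitely many. The case $F=F'$ is that of Burger--Mozes groups and is treated in \cite{HR}. We settle all remaining cases.

\begin{introtheorem}\label{thm:trees}
Let $T$ be a locally finite tree in which every vertex has degree at least three. Let $G$ be a locally compact group acting faithfully on $T$, without a proper invariant subtree and without a fixed end. If the pointwise stabiliser of some half-tree is non-compact, then $\rL(G)$ is a non-amenable factor.

Further, let $n\geq3$ and let $F\leq F'\leq \mathrm S_n$ have the same orbits. Then $\rL(\rG(F,F'))$ is amenable if and only if $F=F'$ and $F$ is 2-transitive. If $F\neq F'$, then it is a full factor.
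\end{introtheorem}

Our starting point is the idea behind \cite[Lemma 3.1]{HR}. One passes to the unimodular part and cuts down by the averaging projection of a compact open subgroup. This produces tracial Hecke von Neumann algebras, whose size can be read off from double cosets. Houdayer and Raum find two such algebras in free position. We instead take one infinite dimensional Hecke von Neumann algebra, provided by a rigid stabiliser, and move its projections towards a point with a locally contracting element. The trace lets us control joins of the resulting projections. We obtain non-trivial sequences that commute with a fixed compact open subgroup and live at ever smaller scales of $\Omega$. They show that $\rL(H)'\cap\rL(G)=\CC1$ whenever $H$ is the stabiliser of a clopen set. Amenability of $\rL(G)$ would then give an invariant probability measure on $\Omega$.

Sequences in Hecke corners were used by Arimoto \cite{Ari} for the open amenable subgroup mentioned above. The passage to fullness adapts proper proximality \cite{BIP} to locally compact groups, by means of the counting function used by Farley and Hughes \cite{Far,Hug} for Thompson-like groups. A discrete predecessor of Theorem \ref{thm:neretin} is the theorem of Haagerup and Olesen that Thompson's group $V$ is not inner amenable \cite{HO}.

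Had the factors in Problem \ref{prob:main} been amenable, they would all be isomorphic. Theorem \ref{thm:neretin} thus leads to the following problem, which we do not address.

\begin{introproblem}
Classify the factors $\rL(\cN_{d,k})$ up to isomorphism.
\end{introproblem}

\section{Preliminaries}\label{sec:preliminaries}

All actions are continuous. We fix a compatible metric on the Cantor set $\Omega$. In Sections \ref{sec:preliminaries} to \ref{sec:proof}, $G$ is a locally compact group acting faithfully on $\Omega$.

\subsection{Groups acting on the Cantor set}

Stabilisers of clopen sets are open in $G$. Hence $G$ is totally disconnected, and its compact open subgroups form a basis of identity neighbourhoods. Compact subgroups act equicontinuously on $\Omega$. We write $G_0$ for the kernel of the modular function. It is an open normal subgroup containing every compact subgroup.

Rigid stabilisers are closed and satisfy $g\rR(W)g^{-1}=\rR(gW)$. If $V\cap W=\emptyset$, then $\rR(V)$ and $\rR(W)$ commute.

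Fix clopen partitions $\cP_1,\cP_2,\dotsc$ of $\Omega$, each refining the previous one, with mesh tending to zero. Let $N_i\leq G$ be the subgroup preserving each member of $\cP_i$. These open subgroups decrease to $\{e\}$. They have the following properties.
\begin{enumerate}[label=(N\arabic*)]
\item Given $i$, we have $\rR(W)\leq N_i$ whenever $W$ has sufficiently small diameter.
\item Given $i$ and $g\in G$, we have $gN_ng^{-1}\leq N_i$ for all large $n$.
\item A compact subset of $G$ that meets every $N_i$ contains $e$.
\item If $K,L$ are compact open subgroups, then $K\cap N_i=L\cap N_i$ for all large $i$.
\end{enumerate}
The first two hold because every sufficiently small set lies in a member of $\cP_i$. The third is the finite intersection property. The fourth follows by applying the third to the symmetric difference of $K$ and $L$.

\subsection{Group von Neumann algebras}

We denote by $u_g$ and $\rho_g$ the unitaries of the left and right regular representations on $\rL^2(G)$. Thus $\rL(G)=\{u_g\mid g\in G\}''=\{\rho_g\mid g\in G\}'$. For a closed subgroup $H\leq G$, we identify $\rL(H)$ with $\{u_h\mid h\in H\}''$. An operator is said to commute with $H$ if it commutes with $\rL(H)$. See \cite[Section 2]{HR} and \cite{Tak} for this background.

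Let $K\leq G$ be a compact open subgroup and let $\xi_K\in\rL^2(G)$ be its normalised indicator function. We consider the normal state
\[
\omega_K(x)=\langle x\xi_K,\xi_K\rangle,\qquad\text{so that}\qquad \omega_K(u_g)=1_K(g).
\]
The vectors $u_g\xi_K$, $gK\in G/K$, form an orthonormal basis of the space of right $K$-invariant functions. This space contains $\rL(G)\xi_K$. The averaging projection $p_K=\int_Ku_k\,\mathrm dk$ projects onto the closed span of the right translates of $\xi_K$. So for $x\in\rL(G)$, we have $x\xi_K=0$ if and only if $xp_K=0$.

\begin{lemma}\label{lem:states}
Let $K,L\leq G$ be compact open subgroups and $x\in\rL(G)$.
\begin{enumerate}
\item We have $\omega_K(u_gxu_g^*)=\omega_{g^{-1}Kg}(x)$ for $g\in G$. If $H\leq G$ is closed and $K\cap H=L\cap H$, then $\omega_K=\omega_L$ on $\rL(H)$.
\item If $L\leq K$, then $x\xi_K$ is a linear combination of the vectors $\rho_kx\xi_L$, $k\in K$. Moreover, $\omega_K\leq[K:L]\,\omega_L$.
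\item If $x\xi_K$ is supported in $K$ for every compact open subgroup $K$, then $x\in\CC1$.
\item We have $\bigcap_i\rL(N_i)=\CC1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By normality, it suffices to check (i) on the canonical unitaries, where it is clear. For (ii), write $\xi_K$ as $[K:L]^{-1/2}$ times a sum of $[K:L]$ vectors of the form $\rho_k\xi_L$. Then apply $x$ and use the triangle inequality.

In (iii), we have $x\xi_K=c_K\xi_K$ for scalars $c_K$, and hence $xp_K=c_Kp_K$. The projections $p_K$ increase to $1$ as $K$ decreases to $\{e\}$. So $c_K$ does not depend on $K$, and $x$ is scalar.

If $x\in\bigcap_i\rL(N_i)$, then $x\xi_K$ is supported in $\bigcap_iN_iK$. This set equals $K$ by (N3). So (iv) follows from (iii).
\end{proof}

\subsection{Hecke von Neumann algebras}

If $K\leq H\leq G$ with $K$ compact open, then $p_K\rL(H)p_K$ is the Hecke von Neumann algebra of $(H,K)$. The state $\omega_K$ is faithful on it. Its dimension is at least $|K\backslash H/K|$, because $p_Ku_gp_K\xi_K$ is non-zero and supported in $KgK$. We put
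\[
A_K=\rL(G_0)\cap\rL(K)'.
\]

\begin{lemma}\label{lem:trace}
For $a\in A_K$ and $x\in\rL(G)$, we have
\[
\omega_K(ax)=\omega_K(xa)\qquad\text{and}\qquad\|xa\xi_K\|\leq\|a\|\,\|x\xi_K\|.
\]
If $p,q\in A_K$ are projections, then $\omega_K(p\vee q)\leq\omega_K(p)+\omega_K(q)$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the Plancherel weight, normalised by $\varphi(p_K)=1$. Then $\omega_K(x)=\varphi(p_Kxp_K)$. The modular group of $\varphi$ fixes $\rL(G_0)$ pointwise. So $ap_K=p_Ka$ lies in the centraliser of the restriction of $\varphi$ to $p_K\rL(G)p_K$, which gives the first identity. With $b=(\|a\|^2-aa^*)^{1/2}\in A_K$, it yields
\[
\omega_K(a^*x^*xa)+\omega_K(bx^*xb)=\|a\|^2\omega_K(x^*x).
\]
This proves the inequality. Finally, $\omega_K$ is a trace on $A_K$, and $p\vee q-p$ is equivalent in $A_K$ to a subprojection of $q$.
\end{proof}

\subsection{Amenable von Neumann algebras and full factors}

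The algebra $\rL(G)$ is amenable if it is the range of a norm one projection defined on $\mathrm B(\rL^2(G))$. Such a projection is positive and $\rL(G)$-bimodular. Type I von Neumann algebras are amenable, and so are those generated by a representation of a nuclear $\Cstar$-algebra.

Let $M$ be a factor with separable predual. A bounded sequence $(x_n)$ in $M$ is centralising if $\|x_n\psi-\psi x_n\|\to0$ for all $\psi\in M_*$. This implies $x_ny-yx_n\to0$ strongly for all $y\in M$. The factor $M$ is full if and only if every centralising sequence satisfies $x_n-c_n1\to0$ $*$-strongly for some scalars $c_n$. See \cite{Con74} for both facts.

\section{Basic results on projections in Hecke von Neumann algebras}\label{sec:projections}

The aim of this section is Proposition \ref{prop:projections}, which provides invariant projections at every scale of $\Omega$, with traces bounded away from $0$ and $1$. The first lemma follows the reduction to the unimodular part and the count of double cosets in \cite[Lemma 3.1]{HR}.

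\begin{lemma}\label{lem:hecke}
Let $R\leq G$ be a closed non-compact subgroup normalised by a compact open subgroup $L$. Then $\rL(R\cap G_0)\cap A_L$ contains infinitely many pairwise orthogonal projections $q$ with $\omega_L(q)>0$.
\end{lemma}

\begin{proof}
Put $R_0=R\cap G_0$. The group $RL$ is open and non-compact, and the kernel of its modular function is $R_0L$. If $R_0L$ were compact, then $RL$ would have a compact open normal subgroup. It would be unimodular and hence equal to $R_0L$, a contradiction. So $L\backslash R_0L/L$ is infinite, and $p_L\rL(R_0L)p_L$ is infinite dimensional.

The map $a\mapsto ap_L$ is a normal $*$-homomorphism from $\rL(R_0)\cap A_L$ to $p_L\rL(R_0L)p_L$. It is surjective, since it maps $\int_Lu_{lrl^{-1}}\,\mathrm dl$ to $p_Lu_rp_L$ for $r\in R_0$. So it identifies a direct summand of $\rL(R_0)\cap A_L$ with this Hecke von Neumann algebra. The summand is infinite dimensional and $\omega_L$ is faithful on it. The lemma follows.
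\end{proof}

Given a compact open subgroup $K$ and a projection $q\in\rL(G_0)$, we write
\[
[q]_K=\bigvee_{k\in K}u_kqu_k^*\in A_K.
\]

\begin{lemma}\label{lem:saturation}
Let $K'$ be an open normal subgroup of $K$ and let $q\in A_{K'}$ be a projection. Then
\[
\omega_{K'}([q]_K)\leq[K:K']\,\omega_{K'}(q)\qquad\text{and}\qquad
\omega_K([q]_K)\leq[K:K']^2\,\omega_{K'}(q).
\]
\end{lemma}

\begin{proof}
The projection $q$ has at most $[K:K']$ conjugates under $K$. They all lie in $A_{K'}$ and have the same value under $\omega_{K'}$. Lemma \ref{lem:trace} gives the first inequality, and Lemma \ref{lem:states}(ii) then gives the second.
\end{proof}

\begin{proposition}\label{prop:projections}
Assume the hypotheses of Theorem \ref{thm:main}. Let $W$ be a non-empty clopen set and $K$ a compact open subgroup preserving $W$. Then there is $c>0$ such that for every $n$ there is a projection
\[
e_n\in\rL(\rR(W)\cap N_n)\cap A_K\qquad\text{with}\qquad c\leq\omega_K(e_n)\leq\tfrac12.
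\]
\end{proposition}

\begin{proof}
By (b), some $h\in G$ contracts a non-empty clopen set $B$. After conjugating, we may assume by minimality that the limit point of the sets $h^jB$ lies in $W$. Choose an open normal subgroup $K'$ of $K$ contained in $hKh^{-1}$, and put $C=[K:K']$. By (N4) and Lemma \ref{lem:states}(i), there is $i$ such that
\begin{equation}\label{eq:agree}
\omega_K=\omega_{K'}=\omega_{hKh^{-1}}=\omega_{h^{-1}Kh}\quad\text{on }\rL(N_i).
\end{equation}
Replacing $B$ by $h^jB$ for a large $j$, we may assume that $h^jB\subset W$ and $\rR(h^jB)\leq N_i$ for all $j\geq0$. We show that $c=1/(4C)$ works. It suffices to consider $n\geq i$.

By equicontinuity of $K$ and (N1), there is $m$ such that
\begin{equation}\label{eq:deep}
\rR(kh^jB)\leq N_n\cap h^{-1}N_nh\qquad\text{for all }k\in K\text{ and }j\geq m.
\end{equation}
Let $L$ be the stabiliser of $B$ in $K$. By (a), Lemma \ref{lem:hecke} applies to $\rR(B)$ and $L$. For a projection $q$ in the resulting family, put
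\[
q_j=u_h^jqu_h^{-j}\qquad\text{and}\qquad t_j=\omega_K([q_j]_K).
\]
By \eqref{eq:deep}, we have $[q_j]_K\in\rL(\rR(W)\cap N_n)\cap A_K$ for $j\geq m$. Since $L\cap\rR(B)=K\cap\rR(B)$, Lemma \ref{lem:states}(i) and \eqref{eq:agree} give
\begin{equation}\label{eq:constant}
\omega_K(q_j)=\omega_K(q)=\omega_L(q)>0\qquad\text{for all }j\geq0.
\end{equation}

Choose an open normal subgroup $K''$ of $K$ contained in $h^mLh^{-m}$. As $q$ runs through our infinite family, the projections $q_m$ are pairwise orthogonal and lie in $A_{K''}$. So $\omega_{K''}(q_m)$ takes arbitrarily small values. By Lemma \ref{lem:saturation}, we can fix $q$ such that $t_m\leq1/4$.

Let $j\geq m$ and put $r=u_h[q_j]_Ku_h^*$. This projection dominates $q_{j+1}$ and lies in $A_{K'}$. It also lies in $\rL(N_n)$ by \eqref{eq:deep}. So \eqref{eq:agree} and Lemma \ref{lem:saturation} yield
\begin{equation}\label{eq:growth}
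t_{j+1}=\omega_{K'}([q_{j+1}]_K)\leq\omega_{K'}([r]_K)\leq C\omega_{K'}(r)=C\omega_{hKh^{-1}}(r)=Ct_j.
\end{equation}

\emph{Case 1.} There is $j>m$ with $t_j>1/4$. Take the least such $j$. Then $c\leq t_{j-1}\leq1/4$ by \eqref{eq:growth}, and we put $e_n=[q_{j-1}]_K$.

\emph{Case 2.} We have $t_j\leq1/4$ for all $j\geq m$. By (N1), the projection $q_\infty=\bigwedge_l\bigvee_{j\geq l}q_j$ lies in $\bigcap_s\rL(N_s)=\CC1$. By \eqref{eq:constant} and normality, $\omega_K(q_\infty)>0$. Hence $q_\infty=1$. So the projections $f_l=\bigvee_{j=m}^l[q_j]_K$ increase to $1$. We have $\omega_K(f_m)\leq1/4$, and Lemma \ref{lem:trace} gives $\omega_K(f_{l+1})\leq\omega_K(f_l)+1/4$. Thus $1/4\leq\omega_K(f_l)\leq1/2$ for some $l$, and we put $e_n=f_l$.
\end{proof}

\section{Stabilisers of clopen sets}\label{sec:commutants}

Throughout this section we assume the hypotheses of Theorem \ref{thm:main}. We use the projections of Section \ref{sec:projections} to compute the relative commutant of $\rL(N_i)$ in $\rL(G)$.

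Fix a free ultrafilter $\cU$ on $\NN$. Let $\cD$ be the $*$-algebra of bounded sequences $a=(a_n)$ in $\rL(G)$ such that, for each $i$, we have $a_n\in\rL(N_i)$ for all large $n$. By (N2), the group $G$ acts on $\cD$ via $g\cdot a=(u_ga_nu_g^*)$. By Lemma \ref{lem:states}(iv), there is a scalar $\tau(a)$ such that
\begin{equation}\label{eq:tau}
\lim_{n\to\cU}a_n=\tau(a)1\qquad\text{in the $\sigma$-weak topology.}
\end{equation}
Then $\tau$ is a $G$-invariant state on $\cD$. We put $\|a\|_2=\tau(a^*a)^{1/2}$.

Let $\cA\subset\cD$ consist of the sequences whose terms all lie in $A_K$, for some compact open subgroup $K$ depending on the sequence. This subalgebra is $G$-invariant. For $a\in\cA$, the subgroup
\[
S(a)=\{g\in G\mid\|g\cdot a-a\|_2=0\}
\]
is open. We say that $a$ is \emph{carried by} a clopen set $W$ if $a_n\in\rL(\rR(W))$ for all $n$.

\begin{lemma}\label{lem:support}
Let $a\in\cD$ have all its terms in $A_L$, where $L$ is a compact open subgroup. If $x\in\rL(G)$ commutes with $a_n$ for all large $n$, then $x\xi_L$ is supported in $S(a)$.
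\end{lemma}

\begin{proof}
For $y,y'\in\rL(G)$, put
\[
\beta(y\xi_L,y'\xi_L)=\lim_{n\to\cU}\langle a_ny\xi_L,y'a_n\xi_L\rangle.
\]
By Lemma \ref{lem:trace}, the right-hand side is bounded in absolute value by $\sup_n\|a_n\|^2\,\|y\xi_L\|\,\|y'\xi_L\|$. So $\beta$ is well-defined and extends to a bounded sesquilinear form on the right $L$-invariant functions. For $g,g'\in G$, Lemma \ref{lem:trace} and \eqref{eq:tau} give
\[
\beta(u_g\xi_L,u_{g'}\xi_L)
=\lim_{n\to\cU}\omega_L\bigl(u_{g'^{-1}g}\,(u_g^*a_nu_g)\,a_n^*\bigr)
=1_L(g'^{-1}g)\,\psi(g),
\]
where $\psi(g)=\tau((g^{-1}\cdot a)a^*)$. Since $\tau=\lim_{\cU}\omega_L$, Lemma \ref{lem:trace} also shows that $\psi(g)=\tau(a^*(g^{-1}\cdot a))$.

Write $x\xi_L=\sum_{gL}c_gu_g\xi_L$. The previous formula yields $\beta(x\xi_L,x\xi_L)=\sum_{gL}|c_g|^2\psi(g)$. On the other hand, $x$ commutes with $a_n$, so \eqref{eq:tau} gives
\[
\beta(x\xi_L,x\xi_L)=\lim_{n\to\cU}\|a_nx\xi_L\|^2=\|a\|_2^2\sum_{gL}|c_g|^2.
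\]
Subtracting and taking real parts, we find $\sum_{gL}|c_g|^2\|g^{-1}\cdot a-a\|_2^2=0$. Thus $c_g=0$ unless $g\in S(a)$.
\end{proof}

We next show that the groups $S(a)$ have trivial intersection. Let
\[
\delta:\rL(G)\to\rL(G\times G)=\rL(G)\mathbin{\overline\otimes}\rL(G),\qquad\delta(u_g)=u_g\otimes u_g,
\]
be the normal embedding given by the diagonal subgroup.

\begin{lemma}\label{lem:contraction}
Let $h\in G$ be locally contracting and let $K$ be a compact open subgroup. There is a non-empty clopen set $B$ such that, for all $x,y\in\rL(\rR(B))$,
\[
(\omega_K\otimes\omega_K)\bigl(\delta(y)^*(u_h\otimes1)\delta(x)(u_h^*\otimes1)\bigr)=\overline{\omega_K(y)}\,\omega_K(x).
\]
\end{lemma}

\begin{proof}
By (N4), there is $i$ with $h(K\cap N_i)h^{-1}\leq K$. Choose a set $B$ contracted by $h$ such that $\rR(h^jB)\leq N_i$ for all $j\geq0$. We claim that
\begin{equation}\label{eq:coset}
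hth^{-1}\in tK\iff t\in K\qquad\text{for }t\in\rR(B).
\end{equation}
The implication from right to left holds by the choice of $i$. Conversely, put $t_j=h^jth^{-j}\in N_i$ and assume that $t_0^{-1}t_1\in K$. By induction, $t_j^{-1}t_{j+1}\in K\cap N_i$ for all $j\geq0$. So every $t_j$ lies in $tK$. As $t_j\in\rR(h^jB)$, properties (N1) and (N3) show that $e\in tK$. This proves the claim.

Both sides of the desired identity are separately $\sigma$-weakly continuous in $x$ and $y$. We may thus take $x=u_t$ and $y=u_s$ with $s,t\in\rR(B)$. The left-hand side is then $1_K(s^{-1}hth^{-1})1_K(s^{-1}t)$, which equals $1_K(s)1_K(t)$ by \eqref{eq:coset}.
\end{proof}

\begin{proposition}\label{prop:faithful}
The normal subgroup $Z=\bigcap_{a\in\cA}S(a)$ is trivial.
\end{proposition}

\begin{proof}
The construction of $\cD$ and $\tau$ only uses faithfulness of the action. We apply it to $G\times G$ acting on $\Omega\sqcup\Omega$, with the subgroups $N_i\times N_i$. This gives an algebra $\cD_2$ with a $(G\times G)$-invariant state $\tau_2$. Applying $\delta$ termwise maps $\cD$ into $\cD_2$. We have $\tau_2\circ\delta=\tau$ and $\delta(g\cdot a)=(g,g)\cdot\delta(a)$. For $a\in\cA$, consider the subgroup
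\[
P(a)=\{s\in G\mid\|(s,e)\cdot\delta(a)-\delta(a)\|_2=0\}.
\]
It has the following properties.
\begin{itemize}
\item $P(g\cdot a)=gP(a)g^{-1}$ for all $g\in G$.
\item $P(z\cdot a)=P(a)$ for all $z\in Z$, since $\|\delta(z\cdot a)-\delta(a)\|_2=0$.
\item If $a$ is carried by $W$ and $V\cap W=\emptyset$, then $\rR(V)\leq P(a)$.
\end{itemize}

Assume that $Z\neq\{e\}$. By (b), some $h_0\in Z$ contracts a non-empty clopen set $W$. Take projections $(e_n)$ for $W$ as in Proposition \ref{prop:projections}. Put $t=\tau((e_n))\in(0,1)$ and $a=(e_n-t1)$. Then $a\in\cA$ is carried by $W$ and satisfies
\[
\tau(a)=0\qquad\text{and}\qquad\|a\|_2^2=t(1-t)>0.
\]

Choose $z\in Z$ and a non-empty clopen set $V$ with $zV\cap V=\emptyset$. We claim that $\rR(V)\leq P(g\cdot a)$ for every $g\in G$. For large $j$, the set $gh_0^jW$ is either disjoint from $V$ or contained in $V$. So one of the sequences $gh_0^j\cdot a$ and $zgh_0^j\cdot a$ is carried by a set disjoint from $V$. Both lie in the $Z$-orbit of $g\cdot a$, because $Z$ is normal. The claim follows from the last two properties above.

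Hence $\bigcap_{g\in G}P(g\cdot a)$ is a non-trivial normal subgroup of $G$. By (b), it contains a locally contracting element $h$. Choose $B$ as in Lemma \ref{lem:contraction}, for $h$ and any $K$. Since $W$ is contracted by $h_0$ and the action is minimal, there is $g\in G$ with $gW\subset B$. The sequence $b=g\cdot a$ is carried by $B$, and $h\in P(b)$. Lemma \ref{lem:contraction} now gives
\[
0<\|b\|_2^2=\tau_2\bigl(\delta(b)^*\,((h,e)\cdot\delta(b))\bigr)=|\tau(b)|^2=0,
\]
which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:commutant}
If $H\leq G$ is the stabiliser of a clopen set, then $\rL(H)'\cap\rL(G)=\CC1$.
\end{theorem}

\begin{proof}
Let $x\in\rL(H)'\cap\rL(G)$. Since $H$ contains some $N_i$, the operator $x$ commutes with almost all terms of every sequence in $\cD$.

Let $K$ be a compact open subgroup and $g\notin K$. The groups $S(a)$ are closed and have trivial intersection. By compactness of $gK$, there are $a^1,\dotsc,a^r\in\cA$ such that $S=S(a^1)\cap\dotsb\cap S(a^r)$ is disjoint from $gK$. Choose an open subgroup $L\leq K$ such that all terms of these sequences lie in $A_L$. By Lemma \ref{lem:support}, $x\xi_L$ is supported in $S$. By Lemma \ref{lem:states}(ii), $x\xi_K$ is supported in $SK$, which is disjoint from $gK$. Thus $x\xi_K$ is supported in $K$, and Lemma \ref{lem:states}(iii) shows that $x$ is scalar.
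\end{proof}

\section{Proof of Theorem \ref{thm:main} and a criterion for fullness}\label{sec:proof}

Both non-amenability and fullness rest on the following consequence of Theorem \ref{thm:commutant}.

\begin{lemma}\label{lem:no-measure}
Assume the hypotheses of Theorem \ref{thm:main}. Let $\Theta$ be a finitely additive map from the clopen subsets of $\Omega$ to the positive elements of $\rL(G)$. If $\Theta(gU)=u_g\Theta(U)u_g^*$ for all $g$ and $U$, then $\Theta(\Omega)=0$.
\end{lemma}

\begin{proof}
The operator $\Theta(U)$ commutes with the stabiliser of $U$, so it is scalar by Theorem \ref{thm:commutant}. Thus $\Theta$ is an invariant, finitely additive, finite measure. Let $B$ be a non-empty clopen set that is contracted to a point. The orbit of this point is infinite, so $B$ has arbitrarily many pairwise disjoint translates. Hence $\Theta(B)=0$. By minimality, finitely many translates of $B$ cover $\Omega$.
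\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:commutant} shows that $\rL(G)$ is a factor. Suppose that there is a norm one projection $E:\mathrm B(\rL^2(G))\to\rL(G)$. Fix $o\in\Omega$. For a clopen set $U$, let $m_U$ be the operator of multiplication by the function $g\mapsto1_U(go)$. Then $u_gm_Uu_g^*=m_{gU}$. So Lemma \ref{lem:no-measure} applies to $\Theta(U)=E(m_U)$. This contradicts $\Theta(\Omega)=1$. Hence $\rL(G)$ is non-amenable. The remaining statements follow by considering the regular representation.
\end{proof}

The next definition is a variant of Hughes' similarity structures \cite{Hug}.

\begin{definition}\label{def:similarity}
A \emph{similarity structure} on $\Omega$ consists of
\begin{itemize}
\item a family $\cB$ of non-empty clopen sets, called balls, of which only finitely many have diameter greater than any given positive number, and
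\item a set of homeomorphisms between balls, called similarities, that is closed under inverses and under composition of composable pairs.
\end{itemize}
For $g\in G$, put
\[
D(g)=\{B\in\cB\mid g^{-1}|_B\text{ is not a similarity}\}.
\]
The structure is \emph{proper} for $G$ if each $D(g)$ is finite, the map $g\mapsto D(g)$ is locally constant, and $|D(g)|\to\infty$ as $g$ leaves compact subsets of $G$.
\end{definition}

\begin{proposition}\label{prop:full}
Assume the hypotheses of Theorem \ref{thm:main}. If $G$ is second countable and admits a proper similarity structure, then $\rL(G)$ is full.
\end{proposition}

\begin{proof}
For a clopen set $U$, put $\nu_U(g)=|\{B\in D(g)\mid B\subset U\}|$. Let $s\in G$. If $B\in D(gs)\setminus D(g)$, then $g^{-1}B\in D(s)$. By symmetry, we obtain
\[
|\nu_U(gs)-\nu_U(g)|\leq|D(s)|+|D(s^{-1})|.
\]
The map $B\mapsto sB$ is a bijection from $\cB\setminus D(s^{-1})$ onto $\cB\setminus D(s)$. For $B$ in its domain, we have $sB\in D(sg)$ if and only if $B\in D(g)$. Hence
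\[
|\nu_{sU}(sg)-\nu_U(g)|\leq|D(s)|+|D(s^{-1})|.
\]
If $U$ and $V$ are disjoint clopen sets, then only finitely many balls meet both. So $\nu_{U\cup V}-\nu_U-\nu_V$ is bounded.

We regard $\eta_U=\nu_U/(1+\nu_\Omega)$ as a multiplication operator on $\rL^2(G)$. By these estimates and properness, each of
\begin{equation}\label{eq:vanishing}
\rho_s\eta_U\rho_s^*-\eta_U,\qquad u_s\eta_Uu_s^*-\eta_{sU},\qquad\eta_{U\cup V}-\eta_U-\eta_V,\qquad1-\eta_\Omega
\end{equation}
is multiplication by a function in $\mathrm C_0(G)$.

Let $(x_n)$ be a centralising sequence in $\rL(G)$ and fix a compact open subgroup $K$. After subtracting scalars, we may assume that $\omega_K(x_n)=0$. Let $\cU$ be any free ultrafilter. The weak limit of $x_n$ along $\cU$ is central, hence scalar, hence zero. Define a positive map on $\mathrm B(\rL^2(G))$ by the weak limit
\[
\Phi(y)=\lim_{n\to\cU}x_n^*yx_n.
\]
It commutes with conjugation by $\rho_s$, since $x_n\in\rL(G)$. It also commutes with conjugation by $u_s$, since $x_nu_s^*-u_s^*x_n\to0$ strongly.

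We claim that $\Phi(f)=0$ for $f\in\mathrm C_0(G)$. Let $\xi\in\rL^2(G)$ be right invariant under a compact open subgroup $L$. The vectors $x_n\xi$ are right $L$-invariant and tend weakly to zero along $\cU$. Multiplication by $f$ is compact on the space of right $L$-invariant functions. So $\|fx_n\xi\|\to0$ along $\cU$. Such vectors $\xi$ are dense, which proves the claim.

Thus $\Phi$ vanishes on all operators in \eqref{eq:vanishing}. Put $\Theta(U)=\Phi(\eta_U)$. The first of these operators shows that $\Theta(U)$ commutes with all $\rho_s$, so it lies in $\rL(G)$. The next two show that $\Theta$ is equivariant and finitely additive. The last one and Lemma \ref{lem:no-measure} give
\[
\lim_{n\to\cU}x_n^*x_n=\Theta(\Omega)=0.
\]
Since $\cU$ was arbitrary, $x_n\to0$ strongly. The same argument applies to $(x_n^*)$, so $\rL(G)$ is full.
\end{proof}

\section{Applications to Neretin groups and to groups acting on trees}\label{sec:applications}

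It remains to check the assumptions of Theorem \ref{thm:main} and Proposition \ref{prop:full} for the groups in Theorems \ref{thm:neretin} and \ref{thm:trees}.

\subsection{Neretin groups}

\begin{lemma}\label{lem:piecewise}
Let a locally compact group $G$ act faithfully on $\Omega$. If the rigid stabiliser of every non-empty clopen set contains a locally contracting element, then conditions \textup{(a)} and \textup{(b)} of Theorem \ref{thm:main} hold.
\end{lemma}

\begin{proof}
A group containing a locally contracting element is not equicontinuous, which proves (a). Let $N$ be a non-trivial normal subgroup. Choose $z\in N$ and a non-empty clopen set $W$ with $zW\cap W=\emptyset$. Let $h\in\rR(W)$ contract $B$. The clopen set $B\setminus W$ is fixed pointwise by $h$, so it has at most one point and is therefore empty. The element $hzh^{-1}z^{-1}\in N$ agrees with $h$ on the $h$-invariant set $W$. Hence it contracts $B$.
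\end{proof}

Let $T_{d,k}$ be the rooted tree from the introduction and let $\Omega$ be its space of ends. A ball is the set of ends below a vertex other than the root. A similarity is a map between balls induced by an isomorphism of the corresponding rooted subtrees. The group $\cN_{d,k}$ consists of the homeomorphisms of $\Omega$ that restrict to similarities on the members of some partition into balls. It is a second countable locally compact group, in which the group $\Aut(T_{d,k})$ of rooted automorphisms is compact and open. Fix an order on the children of each vertex. Using only order preserving similarities, one obtains the Higman--Thompson group $V_{d,k}\leq\cN_{d,k}$.

\begin{corollary}\label{cor:thompson}
Let $G$ be a locally compact group acting faithfully on the ends of $T_{d,k}$, with image containing $V_{d,k}$. Then the hypotheses of Theorem \ref{thm:main} hold. In particular, $\rL(G)$ is a non-amenable factor.
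\end{corollary}

\begin{proof}
The group $V_{d,k}$ acts minimally. Given a ball $W$, choose balls $B'\subsetneq B\subsetneq W$. Each of $W\setminus B$ and $W\setminus B'$ is a disjoint union of balls whose number is a positive multiple of $d-1$. After subdividing, these numbers agree. So some element of $V_{d,k}\cap\rR(W)$ maps $B$ onto $B'$ by a similarity. This element contracts $B$, and Lemma \ref{lem:piecewise} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neretin}]
By Corollary \ref{cor:thompson} and Proposition \ref{prop:full}, it suffices to show that the similarity structure above is proper for $\cN_{d,k}$. Each $D(g)$ is finite, and $D(gs)=D(g)$ for $s\in\Aut(T_{d,k})$.

Assume that $|D(g)|\leq r$. The set $D(g)$ is closed under passing to larger balls. So the maximal balls outside $D(g)$ form a partition of $\Omega$ with at most $k+r(d-1)$ members. The element $g^{-1}$ maps them by similarities onto the members of another such partition. There are only finitely many choices for the two partitions and the bijection between them. If $g$ and $g'$ give the same choice, then $g'g^{-1}\in\Aut(T_{d,k})$. Hence $\{g\mid|D(g)|\leq r\}$ is relatively compact.
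\end{proof}

\subsection{Groups acting on trees}

Let $T$ be the $n$-regular tree, with its edges coloured by $\{1,\dotsc,n\}$ so that each colour occurs once at each vertex. An automorphism $g$ induces a permutation $\sigma(g,v)\in\mathrm S_n$ of the colours at every vertex $v$. The Burger--Mozes group $\rU(F)$ consists of those $g$ with $\sigma(g,v)\in F$ for all $v$. Let $F\leq F'\leq\mathrm S_n$ have the same orbits. Call $v$ \emph{singular} for $g$ if $\sigma(g,v)\notin F$. Then $\rG(F,F')$ consists of the elements of $\rU(F')$ with finitely many singular vertices. It carries a second countable locally compact group topology in which $\rU(F)$ is an open subgroup \cite{LB}.

\begin{proof}[Proof of Theorem \ref{thm:trees}]
We first consider a general tree $T$ and a group $G$ as in the theorem. The boundary $\partial T$ is a Cantor set on which $G$ acts faithfully. A group of tree automorphisms without hyperbolic elements fixes either a point of the geometric realisation or a unique end \cite{Tits}. If it is normal in $G$, the set of these fixed points, or this end, is $G$-invariant. Our assumptions then force it to be trivial. So every non-trivial normal subgroup of $G$ contains a hyperbolic element. Such an element contracts every non-empty clopen set that avoids its repelling end. This proves (b).

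The union of the axes of hyperbolic elements of $G$ is an invariant subtree, so it equals $T$. Hence attracting ends are dense in $\partial T$. Every orbit in $\partial T$ has at least two points, so its closure contains all attracting ends. Thus $G$ acts minimally on $\partial T$.

By assumption, $\rR(U)$ is non-compact for some clopen set $U\neq\partial T$. Let $W$ be a non-empty clopen set and choose a hyperbolic element $h$ with attracting end in $W$. By minimality, some translate $gU$ avoids the repelling end of $h$. Then $h^jgU\subset W$ for large $j$, so $\rR(W)$ contains a conjugate of $\rR(U)$. This proves (a), and Theorem \ref{thm:main} gives the first statement.

Now let $G=\rG(F,F')$. If $F=F'$, then $G=\rU(F)$. By \cite[Theorems B and C]{HR}, this group is of type I if $F$ is 2-transitive, and its von Neumann algebra is non-amenable otherwise.

Assume that $F\neq F'$. Fix a vertex $v_0$. For $v\neq v_0$, let $T_v$ be the half-tree of vertices whose path to $v_0$ passes through $v$. We take the sets $\partial T_v$ as balls. Similarities are the maps between balls that are restrictions of elements of $\rU(F)$. An automorphism without singular vertices in $T_v$ agrees on $T_v$ with an element of $\rU(F)$, obtained by repeating its local permutation at $v$ at all vertices outside $T_v$. It follows that $\partial T_v\in D(g)$ if and only if $T_v$ contains $gv_0$ or a singular vertex of $g^{-1}$. So $D(g)$ is finite. Moreover, $D(gs)=D(g)$ for $s$ in the compact open subgroup $\rU(F)_{v_0}$.

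If $|D(g)|\leq r$, then $gv_0$ and all singular vertices of $g^{-1}$ lie within distance $r$ of $v_0$. There are thus finitely many possibilities for the restriction of $g^{-1}$ to the vertices within distance $r+1$ of $v_0$. If two such elements $g,g'$ give the same restriction, then $g'g^{-1}\in\rU(F)_{v_0}$. Hence the similarity structure is proper.

Finally, fix $v\neq v_0$ and let $w$ be a vertex of $T_v$. Let $\alpha$ be the colour of the edge leading from $w$ towards $v_0$. Since $F'=FF'_\alpha$, there is a permutation in $F'_\alpha\setminus F$. We define an automorphism $g_w$ that fixes $w$ and every vertex outside $T_w$, and that has this local permutation at $w$. As $F$ and $F'$ have the same orbits, we can extend it outwards through $T_w$ using only permutations in $F$. Then $g_w\in G$, and $w$ is singular for $g_w^{-1}$. So $|D(g_w)|$ is unbounded as $w$ runs through $T_v$. Since $D$ is locally constant, the pointwise stabiliser of the half-tree complementary to $T_v$ is non-compact.

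The group $G$ contains the colour preserving automorphisms, which act transitively on vertices and fix no end. So the first part of the proof applies to $G$. Theorem \ref{thm:main} and Proposition \ref{prop:full} show that $\rL(G)$ is a non-amenable full factor.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ari} R.~Arimoto. On the type of the von Neumann algebra of an open subgroup of the Neretin group. \emph{Proc. Amer. Math. Soc. Ser. B} 9 (2022), 311--316.

\bibitem{BCGM} U.~Bader, P.-E.~Caprace, T.~Gelander and S.~Mozes. Simple groups without lattices. \emph{Bull. Lond. Math. Soc.} 44 (2012), 55--67.

\bibitem{BIP} R.~Boutonnet, A.~Ioana and J.~Peterson. Properly proximal groups and their von Neumann algebras. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021), 445--482.

\bibitem{CDM} P.-E.~Caprace and T.~De Medts. Simple locally compact groups acting on trees and their germs of automorphisms. \emph{Transform. Groups} 16 (2011), 375--411.

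\bibitem{CKM} P.-E.~Caprace, M.~Kalantar and N.~Monod. A type I conjecture and boundary representations of hyperbolic groups. arXiv:2110.00190.

\bibitem{CLM} P.-E.~Caprace, A.~Le Boudec and N.~Matte Bon. Piecewise strongly proximal actions, free boundaries and the Neretin groups. arXiv:2107.07765.

\bibitem{Con74} A.~Connes. Almost periodic states and factors of type ${\rm III}_1$. \emph{J. Funct. Anal.} 16 (1974), 415--445.

\bibitem{Con76} A.~Connes. Classification of injective factors. \emph{Ann. of Math.} 104 (1976), 73--115.

\bibitem{Far} D.~Farley. Proper isometric actions of Thompson's groups on Hilbert space. \emph{Int. Math. Res. Not.} (2003), 2409--2414.

\bibitem{HO} U.~Haagerup and K.~K.~Olesen. Non-inner amenability of the Thompson groups $T$ and $V$. \emph{J. Funct. Anal.} 272 (2017), 4838--4852.

\bibitem{HM} C.~Houdayer and B.~Morando. The type I conjecture for locally compact groups acting on trees. arXiv:2611.34793.

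\bibitem{HR} C.~Houdayer and S.~Raum. Locally compact groups acting on trees, the type I conjecture and non-amenable von Neumann algebras. arXiv:1610.00884.

\bibitem{Hug} B.~Hughes. Local similarities and the Haagerup property. \emph{Groups Geom. Dyn.} 3 (2009), 299--315.

\bibitem{Kap} C.~Kapoudjian. Simplicity of Neretin's group of spheromorphisms. \emph{Ann. Inst. Fourier} 49 (1999), 1225--1240.

\bibitem{LP} A.~T.-M.~Lau and A.~L.~T.~Paterson. Inner amenable locally compact groups. \emph{Trans. Amer. Math. Soc.} 325 (1991), 155--169.

\bibitem{LB} A.~Le Boudec. Groups acting on trees with almost prescribed local action. \emph{Comment. Math. Helv.} 91 (2016), 253--293.

\bibitem{Mor} B.~Morando. The regular representation of Neretin groups is factorial. arXiv:2506.24029.

\bibitem{Rau} S.~Raum. $\Cstar$-simplicity of locally compact Powers groups. arXiv:1505.07793.

\bibitem{Tak} M.~Takesaki. \emph{Theory of operator algebras II}. Springer, 2003.

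\bibitem{Tits} J.~Tits. Sur le groupe des automorphismes d'un arbre. In \emph{Essays on topology and related topics}, 188--211. Springer, 1970.

\end{thebibliography}

\end{document}
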